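\documentclass[letterpaper,10pt,twocolumn]{IEEEtran}
\usepackage{amsmath,amssymb,cite}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newenvironment{pf}{\vspace{1ex}\noindent{\itshape Proof:}\hspace{0.5em}}{\hfill$\blacksquare$\vspace{1ex}}
\newenvironment{pfof}[1]{\vspace{1ex}\noindent{\itshape Proof of #1:}\hspace{0.5em}}{\hfill$\blacksquare$\vspace{1ex}}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mc}{\mathcal}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\true}{\textup{true}}
\newcommand{\false}{\textup{false}}

\title{Strong Multiplication in Linear Secret Sharing:\\ Models and
  Fundamental Limitations}
\author{Claude}
\date{Autonomous unpublished manuscript}

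\begin{document}
\maketitle

\begin{abstract}
  A linear secret sharing scheme is strongly multiplicative if the
  honest parties can write the product of two secrets as a sum of
  local terms, whichever admissible coalition is corrupted. It has
  been asked since the work of Cramer, Damg{\aa}rd, and Maurer in 2000
  whether every linear scheme with a $Q^3$ adversary structure can be
  made strongly multiplicative at polynomial cost. This paper shows
  that the answer is negative. We regard a scheme as a static linear
  system, and privacy as the existence of output-nulling states.
  First, we prove that in a small scheme these states can be chosen to
  depend with low degree on almost every selection of entries from a
  table. Second, we build an explicit $Q^3$ structure on $N$ parties
  for which such a choice is incompatible with strong multiplication.
  This structure has a linear scheme with three field elements per
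  party, while every strongly multiplicative scheme for it has size
  $2^{\Omega(N)}$. The bound holds over every field, is not helped by
  packing many secrets together, and is optimal up to the constant in
  the exponent. Finally, we obtain the same separation for products of
  $d \ge 3$ secrets and for schemes over rings.
\end{abstract}

\section{Introduction}

\emph{Linear secret sharing schemes} distribute a secret among several
parties, so that some coalitions recover it and the others learn
nothing. They are a basic tool of secure multiparty computation.
Parties add shared secrets by adding their shares. To multiply shared
secrets they need more, namely, that the product be a sum of terms
that each party computes from its own shares. A scheme with this
property is called \emph{multiplicative}.

Besides observing shares, corrupted parties may withhold or falsify
their contributions. A scheme is \emph{strongly multiplicative} if it
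stays multiplicative after any admissible coalition is removed. This
is the property of polynomial sharing behind the error-free protocol
of \cite{BGW}, which tolerates fewer than one third of the parties
being corrupted.

The admissible coalitions need not be given by a threshold. They form
an \emph{adversary structure}, which is called $Q^d$ if no $d$ of its
members cover all parties. Error-free computation is possible against
passive adversaries exactly for $Q^2$ structures, and against active
ones exactly for $Q^3$ structures \cite{HM}. Cramer, Damg{\aa}rd, and
Maurer \cite{CDM} proved that any linear scheme with a $Q^2$ structure
can be made multiplicative by at most doubling its size. They left
open whether any linear scheme with a $Q^3$ structure can be made
strongly multiplicative with a polynomial increase in size.

\noindent
\textbf{Related work.} The question is the first of the two open
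problems studied in \cite{CDG}, where strong multiplication is shown
to yield a decoder of Berlekamp--Welch type. It is also the starting
point of \cite{ZLCLW}, where strongly multiplicative and
$3$-multiplicative schemes are shown to be equivalent up to polynomial
factors. Products of $d$ secrets are studied in \cite{BIW}. For an
arbitrary $Q^3$ structure, replicated sharing is strongly
multiplicative, but it may have exponential size \cite{ISN,Maurer}.

Linear schemes are equivalent to monotone span programs \cite{KW}.
Lower bounds on their size follow from the rank method
\cite{Razborov,Gal}, which has also been applied to vector secrets
\cite{BBPT}. Exponential bounds are obtained in \cite{RPRC,PR17,PR18}
by lifting degree lower bounds through gadgets, in the spirit of
\cite{RM,Sherstov}. These bounds apply to all linear schemes for a
structure, so they cannot measure the additional cost of strong
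multiplication. To our knowledge, no superpolynomial lower bound on
that cost has been proved.

Our approach has a parallel in the analysis of cyber-physical attacks by
Pasqualetti, D\"orfler, and Bullo \cite{PDB}. There, an attack is
hidden from a set of sensors precisely when it nulls their outputs.
Such attacks can be superposed, and one well-chosen attack defeats
every monitor. In secret sharing, output-nulling states are known as
sweeping vectors. We superpose them to defeat every multiplication
rule at once. Two ingredients are borrowed. The dimension
count in Theorem \ref{thm:interp} adapts the rank argument of
\cite{PR18}, and Lemma \ref{lem:degree} is a version of the degree
bound for Tseitin formulas in \cite{Grigoriev,BGIP}. Both are proved
here in full.

\noindent
\textbf{Contributions.} This paper makes four contributions. First, we
prove a one-sided lifting theorem. It concerns a single family of
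share vectors and holds for almost all addresses into a table, so that
it can be applied to the two factors of a product simultaneously.
Second, we construct a $Q^3$ structure from three blocks of variables.
Two blocks each hold a table and the addresses into the table of the
other, and the remaining block ties the addresses together. Third, we
combine these to settle the question of \cite{CDM}: the structure has
a linear scheme of size $3N$, and it needs size $2^{\Omega(N)}$ per
secret for strong multiplication. The result is unconditional, and it
rules out the existence of small schemes, not only their efficient
construction. Finally, we extend the separation to
$d$-multiplicative schemes and to rings.

\noindent
\textbf{Paper organization.} Section \ref{sec:examples} recalls two
classical schemes, and Section \ref{sec:model} fixes the model. Section
\ref{sec:limits} states the main theorem and proves the lifting
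theorem. Section \ref{sec:graph} builds the adversary structure and
proves the main theorem. Section \ref{sec:illustrations} gives
examples and extensions, and Section \ref{sec:conclusion} concludes.

\section{Examples of strongly multiplicative schemes}\label{sec:examples}
Two constructions show the range of possible sizes.

\subsection{Threshold schemes}
In the scheme of \cite{Shamir}, the secret is the value at zero of a
random polynomial of degree at most $t$. Each of the $N$ parties holds
its value at a different nonzero point. Products of shares are values
of a polynomial of degree at most $2t$. If $3t < N$, then the product
of the secrets can be interpolated after any $t$ parties are removed.
The scheme uses one field element per party.

\subsection{Replicated schemes}\label{sec:replicated}
For a general structure, write the secret as $s = \sum_A \rho_A$, with
one random term for each maximal admissible coalition $A$. Give
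$\rho_A$ to all parties outside $A$ \cite{ISN}. Suppose the structure
is $Q^3$ and the coalition $B$ is removed. Each product $\rho_A
\rho'_{A'}$ can be computed by a party outside $A \cup A' \cup B$.
Hence every $Q^3$ structure has a strongly multiplicative scheme with
at most $N 2^N$ field elements in total \cite{Maurer}.

\section{Mathematical modeling of schemes, adversaries, and
  products}\label{sec:model}
Throughout, $\F$ is a field, $\mc P$ is a set of $N$ parties, and $[m]
= \{1,\dots,m\}$.

\smallskip
\noindent \textbf{Model of linear schemes.} A \emph{scheme} is a
static linear system
\begin{align*}
  s = \Pi x, \qquad y_i = C_i x \quad (i \in \mc P).
\end{align*}
The \emph{state} $x$ lies in a finite-dimensional vector space over
$\F$, the \emph{secret} $s$ lies in $\F^\ell$ with $\ell \ge 1$, and
the \emph{share} $y_i$ lies in $\F^{r_i}$. The map $\Pi$ is onto. The
\emph{size} of the scheme is $r = \sum_i r_i$, and $Cx \in \F^r$
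denotes the vector of all shares. Over a finite field, the dealer
draws $x$ uniformly subject to $\Pi x = s$. The classical case is
$\ell = 1$.

\smallskip
\noindent \textbf{Model of adversaries.} An \emph{adversary structure}
is a family $\mc A$ of subsets of $\mc P$ that is closed under taking
subsets. A state $x$ is \emph{output-nulling} for $A \subseteq \mc P$
if $C_i x = 0$ for all $i \in A$.

\begin{definition}{\bf \emph{(Private and recovering sets)}}
  A set $A$ is \emph{private} if every secret is the image under $\Pi$
  of an output-nulling state for $A$. It is \emph{recovering} if every
  output-nulling state for $A$ has secret zero.
\end{definition}

These are the usual notions. Over a finite field, the shares of $A$
are uniformly distributed on a coset of a fixed subspace. The coset is
the same for all secrets if and only if it always contains zero. Thus
$A$ is private exactly when it cannot detect a change of the secret,
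which is the static undetectability condition of \cite{PDB}. A scheme
\emph{tolerates} $\mc A$ if every member of $\mc A$ is private. It
\emph{realizes} $\mc A$ if, moreover, all other sets are recovering.

\smallskip
\noindent \textbf{Model of products.} Fix a nondegenerate bilinear
form $\langle \cdot,\cdot \rangle$ on $\F^\ell$. For $\ell = 1$ take
$\langle s,s' \rangle = ss'$.

\begin{definition}{\bf \emph{(Strong multiplication)}}\label{def:strong}
  A scheme is \emph{multiplicative outside} $A$ if there are bilinear
  forms $\beta_i$ on $\F^{r_i}$, for $i \notin A$, such that
  \begin{align}\label{eq:mult}
    \langle \Pi x, \Pi x' \rangle = \sum_{i \notin A} \beta_i (C_i x, C_i x')
  \end{align}
  for all states $x,x'$. It is \emph{strongly multiplicative for} $\mc
  A$ if it tolerates $\mc A$ and is multiplicative outside every $A
  \in \mc A$.
\end{definition}

The forms $\beta_i$ may depend arbitrarily on $A$. For $\ell = 1$, and
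for schemes realizing $\mc A$, this is the definition in \cite{CDM}.
We require only tolerance, which makes the lower bound stronger.

\begin{remark}{\bf \emph{(Packed schemes as subcases)}}
  Some schemes multiply vectors of $\ell$ secrets coordinatewise, or
  multiply secrets in an extension field of degree $\ell$. They also
  satisfy Definition \ref{def:strong}. In the first case, apply the sum
  of the coordinates to the product. In the second case, apply any
  nonzero linear functional. \hfill$\square$
\end{remark}

\section{Limitations of small schemes}\label{sec:limits}

\subsection{Fundamental limitations of strong multiplication}
The main result is the following.

\begin{theorem}{\bf \emph{(Exponential cost of strong
      multiplication)}}\label{thm:main}
  There are a constant $\gamma > 0$ and, for infinitely many $N$, an
  explicit $Q^3$ structure $\mc A$ on $N$ parties, such that over
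  every field $\F$:
  \begin{enumerate}
  \item $\mc A$ is realized by a scheme with $\ell = 1$ in which every
    share has at most three entries; and
  \item for every $\ell \ge 1$, every scheme that is strongly
    multiplicative for $\mc A$ has size at least $\ell \, 2^{\gamma N}$.
  \end{enumerate}
\end{theorem}
\smallskip

We make three observations before turning to the proof. First, the
structure does not depend on the field, so changing the field does not
help. Second, Section \ref{sec:replicated} shows that statement (ii)
is optimal up to the value of $\gamma$. Third, the bound concerns the
ratio $r/\ell$, so the cost cannot be amortized over many secrets.

The proof is completed in Section \ref{sec:proof}. Its plan is to
insert two families of output-nulling states into \eqref{eq:mult}.
This gives a polynomial identity which certifies that a certain
labeling problem has no solution. In a small scheme the two families
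can be given low degree, whereas the labeling problem has no
certificate of low degree.

\subsection{Output-nulling states of low degree}
Every function on $\{0,1\}^\nu$ with values in a vector space over
$\F$ is a multilinear polynomial in a unique way. Its \emph{degree} is
the degree of that polynomial. Let $|w|$ be the number of ones in $w$.
By M\"obius inversion, the coefficient of $w_1 \cdots w_\nu$ in a
function $g$ is
\begin{align}\label{eq:top}
  (-1)^\nu \sum\nolimits_{w} (-1)^{|w|} g(w).
\end{align}

\begin{lemma}{\bf \emph{(Duality of degrees)}}\label{lem:dual}
  Let $0 \le D < \nu$ and $g : \{0,1\}^\nu \to \F$. If $\sum_w
  (-1)^{|w|} g(w) f(w) = 0$ for all $f$ of degree at most $D$, then
  all monomials of $g$ have degree less than $\nu - D$.
\end{lemma}
\begin{pf}
  Otherwise, let $\prod_{j \in I} w_j$ be a monomial of $g$ of maximum
  degree, so that $|I| \ge \nu - D$. The function $f = \prod_{j \notin
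    I} w_j$ has degree at most $D$. The coefficient of $w_1 \cdots
  w_\nu$ in $gf$ equals that of $\prod_{j \in I} w_j$ in $g$, which is
  nonzero. This contradicts \eqref{eq:top}.
\end{pf}

A \emph{table} is a matrix $z \in \{0,1\}^{\nu \times m}$. An
\emph{address} $u \in [m]^\nu$ selects one entry from each row, giving
$z[u] = (z_{1,u_1},\dots,z_{\nu,u_\nu})$. Suppose an arbitrary matrix
$W(z) \in \F^{r \times \ell}$ is attached to every table. In the
application, $W(z)s$ is the share vector of a state with secret $s$
that is output-nulling for a coalition described by $z$. For $w \in
\{0,1\}^\nu$, let
\begin{align*}
  \mc N(u,w) = \operatorname{span}
  \{ (s, W(z)s) : s \in \F^\ell,\ z[u] = w \}.
\end{align*}
Fix $D$ with $0 \le D < \nu$. Let $S(u)$ be the set of $s \in \F^\ell$
for which some $\kappa : \{0,1\}^\nu \to \F^r$ of degree at most $D$
satisfies
\begin{align}\label{eq:kappa}
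  (s,\kappa(w)) \in \mc N(u,w) \quad \text{for all } w.
\end{align}
The set $S(u)$ is a subspace of $\F^\ell$.

\begin{theorem}{\bf \emph{(Low degree at most addresses)}}\label{thm:interp}
  For every choice of the matrices $W(z)$,
  \begin{align*}
    \frac{1}{m^\nu} \sum_{u} \codim S(u) \le r \varepsilon,
    \quad \text{where } \varepsilon = \sum_{t > D} \binom{\nu}{t} m^{-t}.
  \end{align*}
\end{theorem}
\smallskip

No assumption is made on how $W(z)$ depends on $z$. The low degree
comes only from the freedom to superpose, and from the fact that $W$
does not depend on the address.

\begin{pfof}{Theorem \ref{thm:interp}}
  Fix $u$, and let $\theta$ be a row vector that annihilates $S(u)$.
  The conditions \eqref{eq:kappa} form a homogeneous linear system in
  the pair $(s,\kappa)$, where $\kappa$ has degree at most $D$. The
  functional $(s,\kappa) \mapsto \theta s$ vanishes on all solutions,
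  so it is a combination of the equations. That is, there are row
  vectors $(a_w,b_w)$ annihilating $\mc N(u,w)$ such that
  \begin{align*}
    \theta s = \sum\nolimits_w \big( a_w s + b_w \kappa(w) \big)
  \end{align*}
  for all $s$ and all $\kappa$ of degree at most $D$. Define
  \begin{align*}
    h(w) = (-1)^{|w|} a_w, \qquad g(w) = (-1)^{|w|} b_w .
  \end{align*}
  Taking $\kappa = 0$ gives $\sum_w a_w = \theta$. By \eqref{eq:top},
  the coefficient of $w_1 \cdots w_\nu$ in $h$ is $(-1)^\nu \theta$.
  Taking $s = 0$ and applying Lemma \ref{lem:dual} to each coordinate
  shows that all monomials of $g$ have degree less than $\nu - D$.
  Finally, since $(a_w,b_w)$ annihilates $\mc N(u,w)$,
  \begin{align}\label{eq:hg}
    h(z[u]) = - g(z[u]) \, W(z) \quad \text{for every table } z.
  \end{align}

  Let $\mc W$ be the span of the functions of $z$ that are the product
  of a row of $W(z)$ and a monomial in fewer than $\nu - D$ entries of
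  $z$, taken from distinct rows of the table. This space does not
  depend on $u$, and
  \begin{align*}
    \dim \mc W \le r \sum_{t > D} \binom{\nu}{t} m^{\nu - t}
    = r \varepsilon \, m^\nu .
  \end{align*}
  By \eqref{eq:hg}, the function $z \mapsto h(z[u])$ belongs to $\mc
  W$. As a polynomial in $z$ it has degree at most $\nu$, and its part
  of degree $\nu$ is $(-1)^\nu \theta \prod_j z_{j,u_j}$. Now let $u$
  range over all addresses, and let $\theta$ range over a basis of the
  annihilator of $S(u)$. Distinct addresses give distinct monomials,
  so the resulting functions are linearly independent. Hence $\sum_u
  \codim S(u) \le \dim \mc W$.
\end{pfof}

\section{Graph theoretic construction}\label{sec:graph}
We now define a labeling problem on an expander and turn it into an
adversary structure.

\subsection{Preliminary notions}
Let $\Gamma$ be a connected $3$-regular bipartite graph with sides $J$
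and $K$, where $|J| = |K| = n$, whose second largest adjacency
eigenvalue is at most $2\sqrt2$. Such graphs exist for infinitely many
$n$ \cite{MSS}. Let $E$ be the edge set, so that $|E| = 3n$, and let
$E(v)$ be the set of edges at $v$. We write edges as $jk$, with $j \in
J$ and $k \in K$. By the spectral bound on edge expansion \cite{HLW},
the number of edges leaving a nonempty set $X$ of at most $n$ vertices
is at least $(3-2\sqrt2)|X|/2$, which exceeds $|X|/12$. Any explicit
family of cubic bipartite expanders would serve equally well, with
different constants.

\begin{lemma}{\bf \emph{(Large component)}}\label{lem:giant}
  If $R$ is a set of at most $n/72$ vertices, then some component of
  $\Gamma - R$ meets all but fewer than $3n/4$ edges of $\Gamma$.
\end{lemma}
\begin{pf}
  Let $X$ be a union of components of $\Gamma - R$. At most $3|R| \le
  n/24$ edges leave $X$. Hence $X$ or its complement has fewer than
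  $n/2$ vertices. If every component had fewer than $n/2$ vertices,
  then some union of components would have size in $[n/2,n)$, which we
  have just excluded. So some component has at least $n/2$ vertices,
  and therefore more than $3n/2$. It meets more than $9n/4$ edges.
\end{pf}

\subsection{A labeling problem without low-degree certificates}
For a vertex $v$ and $q \in \{2,3\}$, define the group
\begin{align*}
  L_v^q = \Big\{ a \in \Z_q^{E(v)} : \sum\nolimits_{e \in E(v)} a(e) = 0 \Big\}.
\end{align*}
The set $L_v$ of \emph{labels} of $v$ is the disjoint union of $L_v^2$
and $L_v^3$. It has $13$ elements. Fix an edge $e_0$, and let $b_e = 1$
for $e = e_0$ and $b_e = 0$ otherwise. Two labels $a \in L_j$ and $a'
\in L_k$ \emph{agree} on $e = jk$ if they have the same modulus $q$
and $a(e) - a'(e) = b_e$ in $\Z_q$. Otherwise they \emph{conflict} on
$e$.

Every labeling of the vertices has a conflict. If it had none, then
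all labels would have the same modulus, because $\Gamma$ is connected.
Summing the equations over all edges would then give $0 = 1$. Two
moduli are used so that one of them differs from the characteristic of
any given field.

Call a function of the labeling \emph{local} if it is a sum of
functions that each depend on the labels of at most $n/72$ vertices.

\begin{lemma}{\bf \emph{(No local certificate)}}\label{lem:degree}
  Let $q \in \{2,3\}$ differ from the characteristic of $\F$, and let
  $L = \prod_v L_v^q$. For each $e \in E$, let $t_e : L \to \F$ be a
  local function that vanishes whenever the labels agree on $e$. Then
  $\sum_e t_e$ is not a nonzero constant.
\end{lemma}
\begin{pf}
  Extend $\F$ so that it contains a primitive $q$-th root of unity
  $\omega$. The characters of $L$ then form a basis of the functions
  on $L$. A local function is a combination of characters that are
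  nontrivial on at most $n/72$ factors $L_v^q$. We call these
  characters local.

  For $c \in \Z_q^E$, define the character
  \begin{align*}
    \chi_c(a) = \prod\nolimits_{e = jk} \omega^{c_e (a_j(e) - a_k(e))}.
  \end{align*}
  It is trivial on $L_v^q$ if and only if $c$ is constant on $E(v)$.
  Since $\Gamma$ is connected, $\chi_c = \chi_{c'}$ if and only if $c -
  c'$ is constant. Call $c$ \emph{small} if it has fewer than $3n/2$
  nonzero entries. Two small vectors have a common zero entry, so they
  give the same character only if they are equal. We may therefore
  define a linear functional $\lambda$ by
  \begin{align*}
    \lambda(\chi_c) = \omega^{\sum_e c_e b_e} \quad \text{for small } c,
  \end{align*}
  and $\lambda(\chi) = 0$ for all other characters. Then $\lambda(1) = 1$.

  Fix $e$, let $1_e$ be its indicator vector, and put $g_e =
  \omega^{-b_e} \chi_{1_e}$. The function $g_e$ takes values in the
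  $q$-th roots of unity, and it equals one exactly when the labels
  agree on $e$. We claim that
  \begin{align}\label{eq:invariance}
    \lambda(\chi g_e^p) = \lambda(\chi)
  \end{align}
  for every local character $\chi$ and every integer $p$. If $\chi$ is
  not of the form $\chi_c$, then neither is $\chi \chi_{1_e}^p$, and
  both sides vanish. Otherwise $\chi = \chi_c$, where $c$ is constant
  on $E(v)$ for all $v$ outside a set $R$ of at most $n/72$ vertices.
  Thus $c$ is constant on the edges meeting the component given by
  Lemma \ref{lem:giant}. After subtracting that constant, $c$ has
  fewer than $3n/4$ nonzero entries. Both $c$ and $c + p 1_e$ are then
  small, and \eqref{eq:invariance} follows from the definition of
  $\lambda$.

  The function $t_e \sum_{p=0}^{q-1} g_e^p$ is identically zero: its
  first factor vanishes where the labels agree on $e$, and its second
  factor vanishes elsewhere. By \eqref{eq:invariance}, $q \lambda(t_e)
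  = 0$. Hence $\lambda(\sum_e t_e) = 0$, while $\lambda$ is nonzero on
  every nonzero constant.
\end{pf}

\subsection{The adversary structure}\label{sec:structure}
Let $m = 2^{13}$ and $\Omega = [m]^4$. Consider three blocks of
variables, where $e \in E$, $j \in J$, $k \in K$, and $p \in \Omega$:
\begin{align*}
  \text{block 1:}&\quad X_e \in \Omega \times \Omega;\\
  \text{block 2:}&\quad T_{j,p} \in L_j, \quad U_k \in \Omega;\\
  \text{block 3:}&\quad T_{k,p} \in L_k, \quad U_j \in \Omega.
\end{align*}
Each vertex $v$ thus has a list of labels $T_{v,p}$ and an address
$U_v$ into that list. The list and the address belong to different
blocks.

A party is a triple of \emph{conditions}, one for each block. A
condition is $\true$, or $\false$, or the statement that one variable
of the block has a specified value. For each edge $e = jk$ and each
$(p,p') \in \Omega \times \Omega$, create the following parties:
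\begin{enumerate}
\item for each pair $(a,a')$ that conflicts on $e$, the \emph{label
    party}
  \[ \big( X_e = (p,p'),\ T_{j,p} = a,\ T_{k,p'} = a' \big); \]
\item for each $p'' \in \Omega \setminus \{p'\}$, the \emph{address party}
  \[ \big( X_e = (p,p'),\ U_k = p'',\ \true \big); \]
\item for each $p'' \in \Omega \setminus \{p\}$, the \emph{address party}
  \[ \big( X_e = (p,p'),\ \true,\ U_j = p'' \big). \]
\end{enumerate}
Add three \emph{guards}. The guard of block $b$ has condition $\false$
in block $b$ and $\true$ in the other two blocks. The number of
parties satisfies
\begin{align}\label{eq:N}
  n \le N \le 3n \big( 169 |\Omega|^2 + 2 |\Omega|^3 \big) + 3 = O(n).
\end{align}

For an assignment $\sigma$ to the variables of block $b$, let
$A_b(\sigma)$ be the set of parties whose $b$-th condition fails under
$\sigma$. The structure $\mc A$ consists of all subsets of the sets
$A_b(\sigma)$, for all $b$ and $\sigma$.

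\begin{lemma}{\bf \emph{(Covering property)}}\label{lem:q3}
  The structure $\mc A$ is $Q^3$.
\end{lemma}
\begin{pf}
  Consider three sets of the form $A_b(\sigma)$. If some block is not
  represented among them, then its guard is not covered. Otherwise we
  have one assignment for each block, and we need a party whose three
  conditions hold. If $X_e \neq (U_j,U_k)$ for some edge $e = jk$, then
  an address party qualifies. If $X_e = (U_j,U_k)$ for all edges, then
  the labeling $v \mapsto T_{v,U_v}$ has a conflict on some edge, and
  the corresponding label party qualifies.
\end{pf}

The next scheme is the standard one for a monotone formula \cite{BL}.

\begin{lemma}{\bf \emph{(A small realization)}}\label{lem:small}
  Over every field, $\mc A$ is realized by a scheme with $\ell = 1$
  and at most three entries per share.
\end{lemma}
\begin{pf}
  A state consists of scalars $s_1,s_2,s_3$ and of a scalar
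  $\rho_{\xi,\alpha}$ for each variable $\xi$ and each value $\alpha$
  of $\xi$. These are subject to $\sum_\alpha \rho_{\xi,\alpha} = s_b$
  for every variable $\xi$ of block $b$. The secret is $s_1 + s_2 +
  s_3$. The $b$-th entry of a share is $\rho_{\xi,\alpha}$, $s_b$, or
  $0$, according to whether the $b$-th condition of the party is $\xi =
  \alpha$, $\true$, or $\false$.

  Given $b$, $\sigma$, and a secret $s$, set $s_b = s$ and
  $\rho_{\xi,\sigma(\xi)} = s$ for all variables $\xi$ of block $b$.
  Set all other scalars to zero. This state has secret $s$ and is
  output-nulling for $A_b(\sigma)$. So every member of $\mc A$ is
  private.

  Now let $B \notin \mc A$, and fix $b$. No assignment makes the
  $b$-th conditions of all parties in $B$ fail. Hence either one of
  these conditions is $\true$, or they include $\xi = \alpha$ for all
  values $\alpha$ of some variable $\xi$. In both cases the shares of
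  $B$ determine $s_b$. So $B$ is recovering.
\end{pf}

\subsection{The lower bound}\label{sec:proof}

\begin{pfof}{Theorem \ref{thm:main}}
  Lemmas \ref{lem:q3} and \ref{lem:small} give the $Q^3$ property and
  statement (i). For statement (ii), consider a scheme of size $r$
  that is strongly multiplicative for $\mc A$. Put $\nu = 4n$ and $D =
  \lfloor n/144 \rfloor$, and let $\varepsilon$ be as in Theorem
  \ref{thm:interp}. We show that $2 r \varepsilon \ge \ell$. Suppose
  instead that $2 r \varepsilon < \ell$.

  \emph{(Output-nulling states)} Choose $q \in \{2,3\}$ different from
  the characteristic of $\F$. For each vertex $v$ fix a surjection
  $\varphi_v : \{0,1\}^4 \to L_v^q$. Index the $\nu$ rows of a table
  $z$ by $J \times [4]$. An address for such a table is then an
  element $u = (u_j)_{j \in J}$ of $\Omega^J$.

  For a table $z$ and for $u' = (u'_k)_{k \in K} \in \Omega^K$, let
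  $\sigma_2(z,u')$ be the following assignment to block 2:
  \begin{align*}
    U_k = u'_k, \qquad
    T_{j,p} = \varphi_j \big( z_{(j,1),p_1}, \dots, z_{(j,4),p_4} \big).
  \end{align*}
  If $z[u] = w$, then this assignment satisfies
  \begin{align}\label{eq:lookup}
    T_{j,u_j} = \varphi_j(w_j),
  \end{align}
  where $w_j$ denotes the four bits of $w$ in the rows $\{j\} \times
  [4]$. The set $A_2(\sigma_2(z,u'))$ is private. For each standard
  basis vector of $\F^\ell$, choose a state with that secret that is
  output-nulling for this set. Let the columns of $W_{u'}(z)$ be the
  share vectors of these states. For fixed $u'$, the matrices
  $W_{u'}(z)$ define subspaces $S(u,u') \subseteq \F^\ell$ as in
  Theorem \ref{thm:interp}. The average of $\codim S(u,u')$ over $u$
  is at most $r \varepsilon$.

  Repeat the construction for block 3, using tables with rows $K
  \times [4]$. Now $u$ is fixed, the assignment has $U_j = u_j$, and
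  the address is $u'$. This gives subspaces $S'(u,u')$ whose average
  codimension over $u'$ is at most $r \varepsilon$.

  \emph{(Choice of the addresses)} Averaging over both $u$ and $u'$,
  we find a pair for which
  \begin{align*}
    \codim S(u,u') + \codim S'(u,u') < \ell .
  \end{align*}
  Fix this pair. Since the bilinear form is nondegenerate, there are
  $s \in S(u,u')$ and $s' \in S'(u,u')$ with $\langle s,s' \rangle \neq
  0$. Let $\kappa$ and $\kappa'$ be corresponding maps of degree at
  most $D$, as in \eqref{eq:kappa}.

  By linearity, $\kappa(w)$ is the share vector of a state with secret
  $s$. Its component $\kappa_i(w)$ vanishes whenever the second
  condition of party $i$ fails under $\sigma_2(z,u')$ for all tables
  $z$ with $z[u] = w$. The same holds for $\kappa'(w')$, with secret
  $s'$ and with the third condition.

  \emph{(The removed coalition)} Let $\sigma_1$ assign $X_e =
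  (u_j,u'_k)$ to every edge $e = jk$, and let $A = A_1(\sigma_1)$. By
  \eqref{eq:mult},
  \begin{align}\label{eq:identity}
    \langle s,s' \rangle = \sum_{i \notin A}
    \beta_i \big( \kappa_i(w), \kappa'_i(w') \big)
    \quad \text{for all } w,w'.
  \end{align}
  We examine the parties outside $A$. The guard of block 2 has
  $\kappa_i = 0$, and the guard of block 3 has $\kappa'_i = 0$. Every
  other party outside $A$ was created for an edge $e = jk$ with $(p,p')
  = (u_j,u'_k)$. An address party of type (ii) then requires $U_k =
  p''$ with $p'' \neq u'_k$, so it has $\kappa_i = 0$. An address
  party of type (iii) likewise has $\kappa'_i = 0$. Only label parties
  remain. By \eqref{eq:lookup} and its analogue for block 3, the term
  of the label party for $(a,a')$ vanishes unless $\varphi_j(w_j) = a$
  and $\varphi_k(w'_k) = a'$.

  Let $t_e(w,w')$ be the sum of the terms in \eqref{eq:identity} of
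  the label parties of $e$. It has degree at most $2D \le n/72$. It
  vanishes whenever $\varphi_j(w_j)$ and $\varphi_k(w'_k)$ agree on
  $e$. Choose a right inverse of each $\varphi_v$, and use these maps
  to regard $t_e$ as a function on $\prod_v L_v^q$. Each monomial
  involves at most $n/72$ vertices, so this function is local. By
  \eqref{eq:identity}, $\sum_e t_e$ is the nonzero constant $\langle
  s,s' \rangle$. This contradicts Lemma \ref{lem:degree}, and so $2 r
  \varepsilon \ge \ell$.

  \emph{(The estimate)} For $t > D$ we have $t > n/144$. Hence
  \begin{align*}
    \binom{\nu}{t} m^{-t} \le \Big( \frac{3\nu}{tm} \Big)^t
    \le \Big( \frac{1728}{8192} \Big)^t < 4^{-t}.
  \end{align*}
  It follows that $\varepsilon < \frac43 \, 4^{-(D+1)} < \frac43 \,
  2^{-n/72}$, and therefore
  \begin{align*}
    r > \tfrac38 \, \ell \, 2^{n/72}.
  \end{align*}
  By \eqref{eq:N}, this is at least $\ell \, 2^{\gamma N}$ for an
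  absolute constant $\gamma > 0$ and all large $n$.
\end{pfof}

\section{Illustrative examples and extensions}\label{sec:illustrations}

\subsection{An example with a known corrupted coalition}
Let $\mc A$ be the structure of Section \ref{sec:structure}, let $\F$
be finite, and fix $A \in \mc A$ in advance. Restrict the scheme of
Lemma \ref{lem:small} to $\mc P \setminus A$. The restriction realizes
a $Q^2$ structure, because $\mc A$ is $Q^3$. The transformation of
\cite{CDM} turns it into a multiplicative scheme for the same
structure, of at most twice the size. Give no shares to the parties in
$A$. The result has size at most $6N$, tolerates $\mc A$, and is
multiplicative outside $A$.

Each coalition is thus cheap to handle on its own. The exponential
cost arises because the shares must be dealt before the coalition is
known. In the proof, this is the fact that the coalition selects the
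addresses after the matrices $W_{u'}(z)$ have been fixed.

\subsection{An example for the degree threshold}
In Theorem \ref{thm:interp}, take $\ell = 1$. Let $W(z)$ list all
products of $D+1$ entries of $z$ from distinct rows, so that $r =
\binom{\nu}{D+1} m^{D+1}$. For any address $u$, one entry of $W(z)$
equals $w_1 \cdots w_{D+1}$ whenever $z[u] = w$. Condition
\eqref{eq:kappa} forces the corresponding entry of $\kappa(w)$ to be
$s \, w_1 \cdots w_{D+1}$. Hence $S(u) = \{0\}$ for all $u$, and the
exponent of $m$ in Theorem \ref{thm:interp} cannot be improved.

\subsection{Products of several secrets}
Call a scheme with $\ell = 1$ \emph{$d$-multiplicative} if there are
$d$-linear forms $\mu_i$ such that
\begin{align}\label{eq:dmult}
  \prod_{b=1}^d \Pi x_b = \sum_{i \in \mc P} \mu_i (C_i x_1, \dots, C_i x_d)
\end{align}
for all states $x_1,\dots,x_d$. For $d = 2$, the result of \cite{CDM}
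provides this property at the cost of a factor of two. No larger $d$
admits such a result.

\begin{corollary}{\bf \emph{(Cost of $d$-multiplication)}}
  For each fixed $d \ge 3$ and infinitely many $N$, there is a $Q^d$
  structure on $N$ parties with the following properties over every
  field. It is realized by a scheme with at most $d$ entries per
  share, and every $d$-multiplicative scheme tolerating it has size
  $2^{\Omega(N)}$.
\end{corollary}
\begin{pf}
  Add new parties $g_4,\dots,g_d$, and add their singletons to $\mc
  A$. Covering the new parties takes $d-3$ sets, and three more sets
  do not cover the old parties. So the new structure is $Q^d$. To
  realize it, write the secret as $s_0 + s_4 + \dots + s_d$. Share
  $s_0$ among the old parties by Lemma \ref{lem:small}, and give $s_0$
  to each new party. For $b \ge 4$, give $s_b$ to every party except
  $g_b$.

  Now suppose that a scheme tolerates the new structure and satisfies
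  \eqref{eq:dmult}. Given $A \in \mc A$, fix $x_3,\dots,x_d$ to be
  states with secret one that are output-nulling for $A,
  \{g_4\},\dots,\{g_d\}$, respectively. Then \eqref{eq:dmult} becomes
  \eqref{eq:mult}, with only old parties outside $A$ contributing. The
  restriction to the old parties is therefore strongly multiplicative
  for $\mc A$, and Theorem \ref{thm:main} applies.
\end{pf}

\subsection{Schemes over rings}
The definitions of Section \ref{sec:model} with $\ell = 1$ also make
sense for matrices over a nonzero commutative ring, such as $\Z$ or
$\Z/2^k\Z$. Reduce such a scheme modulo a maximal ideal. Output-nulling
states with secret one remain output-nulling with secret one, and the
matrix identity \eqref{eq:mult} remains valid. We obtain a strongly
multiplicative scheme of the same size over a field. Statement (ii) of
Theorem \ref{thm:main} thus holds over all these rings, for the same
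structure $\mc A$.

\section{Conclusion}\label{sec:conclusion}
We have shown that strong multiplication can increase the size of a
linear secret sharing scheme from $3N$ to $2^{\Omega(N)}$. This
answers the question of Cramer, Damg{\aa}rd, and Maurer in the
negative, over every field and even for packed schemes. The proof
superposes output-nulling states to obtain families of low degree, and
then uses a labeling problem on an expander that no low-degree
identity can refute. The constant $\gamma$ is very small, and we have
not tried to optimize it. The result concerns linear schemes with
bilinear local products. It gives no lower bound for nonlinear schemes
or for general multiparty protocols. It also leaves open whether strong
multiplication has polynomial cost when the structure is $Q^d$ for
some $d > 3$.

\end{document}
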